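\documentclass[paper=letter, DIV=12, numbers=noenddot]{scrartcl}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[pdfborder={0 0 0}]{hyperref}

\newtheorem{introthm}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\EE}{\mathbb{E}}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Li}{Li}

\title{A configuration model for \\ random translation surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

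\begin{document}
\maketitle

\begin{abstract}
We build a random translation surface from independent ingredients: a uniformly chosen Rauzy permutation, uniform numbers in $[0,1]$, and a uniform point of a simplex. We prove that its law and the Masur--Veech measure are mutually absolutely continuous, uniformly over all strata of Abelian differentials of all genera. Hence a property is typical for Masur--Veech surfaces of large genus if and only if it is typical in this elementary model. The proof rests on an exact formula for the Masur--Veech measure in terms of the inverse determinant of a random Markov chain. We also find the limit of the density as the genus grows. It depends only on the short cycles of the chain and is the same for all strata. As an application, the zippered rectangles of a random translation surface form an expander.
\end{abstract}

\section{Introduction}

Random regular graphs are well understood largely because of the configuration model, which builds them from simple random choices. The Masur--Veech measure on a stratum of translation surfaces \cite{Masur,Veech} is defined by local coordinates and comes with no such construction. In this paper, we supply one.

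The study of the shape of a random translation surface of large genus was begun by Masur, Rafi, and Randecker \cite{MRR}, following Mirzakhani's work on hyperbolic surfaces \cite{Mirzakhani}. They bounded the expected covering radius in every stratum. Since then, under restrictions on the orders of the zeros, Poisson laws have been proved for short saddle connections \cite{MRR2,FS} and for clusters of zeros \cite{CM}, and Bowen, Rafi, and Vallejos have identified the Benjamini--Schramm limit \cite{BRV}. These theorems concern particular local features of the surface. There are also combinatorial models, such as random square-tiled surfaces \cite{Shrestha}, but they are supported on sets of Masur--Veech measure zero. Our model has the same typical behavior as the Masur--Veech measure for every measurable property, local or global, in every stratum.

Let $\kappa=(k_1,\dots,k_\ell)$ be a partition of $2g-2$ into positive integers, and set $n=2g+\ell$. Let $\PP_\kappa$ be the law of a pair $(X,x)$, where $X$ is a unit area surface in $\cH(\kappa)$ chosen with the Masur--Veech probability measure and $x$ is a uniform point of $X$. We forget the labels of the zeros.

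As usual for interval exchanges, a \emph{permutation} $\pi$ is a pair of orderings of an alphabet $\cA$, called the top row and the bottom row, up to renaming of the letters. Let $\cR(\kappa)$ be the set of irreducible permutations on $n$ letters whose suspensions lie in $\cH(\kappa)$ and have a marked regular point at the left end of the base interval. This is a union of at most three Rauzy classes \cite{Boissy}.

Let $e$ be the last letter of the top row and $w$ the last letter of the bottom row. We define a directed graph $\Gamma=\Gamma(\pi)$ with vertex set $\cA$. It has an arc from each letter to its successor in the top row, an arc from each letter to its successor in the bottom row, and one further arc from $e$ to the top successor of $w$. Every vertex has two outgoing arcs, except that $w$ has only one.

\begin{definition}[The configuration model] \label{def:model}
Choose the following independently:
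\begin{itemize}
\item a uniform permutation $\pi\in\cR(\kappa)$,
\item uniform numbers $p_v\in[0,1]$ for $v\ne w$,
\item a uniform point $(a_v)_{v \in \cA}$ of the simplex $\{a_v>0,\ \sum a_v=1\}$,
\item a uniform number $s\in[0,1]$ and a uniform sign.
\end{itemize}
Give the two arcs leaving $v$ the probabilities $p_v$ and $1-p_v$, and give the arc leaving $w$ probability $1$. Let $P$ be the resulting Markov matrix and $\mu$ its stationary probability vector. For each $v$, take a rectangle $R_v$ of area $a_v$ and height
\[
h_v=\sqrt n\,(1-\mu_w)^{-s}\cdot\mu_v .
\]
Zip these rectangles over the permutation $\pi$ so that, for an arc $u\to v$ of probability $p$, the right side of $R_u$ is glued to the left side of $R_v$ along a segment of length $p\,h_u$. If the sign is negative, reflect the surface in the horizontal direction. We denote the law of the resulting pointed surface by $\QQ_\kappa$.
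\end{definition}

\begin{introthm}[Contiguity] \label{thm:main}
For every $\varepsilon>0$, there exists $\delta>0$ such that for every genus $g\ge2$, every partition $\kappa$ of $2g-2$, and every measurable set $E$ of pointed surfaces,
\[
\QQ_\kappa(E)<\delta\ \Longrightarrow\ \PP_\kappa(E)<\varepsilon
\qquad\text{and}\qquad
\PP_\kappa(E)<\delta\ \Longrightarrow\ \QQ_\kappa(E)<\varepsilon .
\]
In particular, along any sequence of strata, a property has Masur--Veech probability tending to $1$ if and only if its probability in the configuration model tends to $1$.
\end{introthm}

We will see that almost every pointed surface arises from exactly one choice of the data in Definition~\ref{def:model}. So $\pi$, $\Gamma$, and $P$ are also defined under $\PP_\kappa$, and the two measures can be compared exactly. Let $1,\xi_2,\dots,\xi_n$ be the eigenvalues of $P$, and set
\[
T=\prod_{i=2}^n(1-\xi_i),\qquad \phi(y)=\frac{-\log(1-y)}{y}.
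\]
Let $\nu$ be the Lebesgue measure in period coordinates, and let $\Vol(\kappa)=2(n-1)\,\nu(\cH_{\le1}(\kappa))$ be the Masur--Veech volume of the stratum with labeled zeros. Let $m_\kappa$ be the number of permutations of the labels that preserve the orders of the zeros.

\begin{introthm}[Exact density] \label{thm:exact}
The density $F_\kappa=d\PP_\kappa/d\QQ_\kappa$ is a constant multiple of $\phi(\mu_w)/T$. Moreover,
\[
\Vol(\kappa)=\frac{4\,m_\kappa}{(n-1)!}\sum_{\pi\in\cR(\kappa)}\int_{[0,1]^{n-1}}\frac{\phi(\mu_w)}{T}\,dp .
\]
\end{introthm}

A determinant of size $n$ might be expected to fluctuate by factors that grow with $n$. Instead, $T$ is essentially determined by a bounded number of short cycles. For a simple directed cycle $\gamma$ in $\Gamma$, let $|\gamma|$ be its length and let its \emph{weight} $p_\gamma$ be the product of the probabilities of its arcs. Define
\begin{equation} \label{eq:WK}
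\rho_j=\frac{2^j-2}{j},\qquad \theta_j=\rho_j\,\big(\zeta(j)-1\big),\qquad
W_K=\prod_{j=2}^K\Bigg(e^{-\theta_j}\prod_{|\gamma|=j}\frac1{1-p_\gamma}\Bigg).
\end{equation}
All limits as $g\to\infty$ in this paper are uniform in $\kappa$.

\begin{introthm}[Limit of the density] \label{thm:limit}
We have
\[
\lim_{K\to\infty}\ \limsup_{g\to\infty}\ \EE_{\QQ_\kappa}\big|F_\kappa-\min(W_K,K)\big|=0 .
\]
As $g\to\infty$, the numbers of simple directed cycles of lengths $j=2,3,\dots$ in $\Gamma$ converge in law to independent Poisson variables. Their means are $\rho_j$ in the configuration model and $\zeta(j)\,\rho_j$ for the Masur--Veech measure.
\end{introthm}

Thus, after a bounded reweighting by its short cycles, the model is as close to the Masur--Veech measure in total variation as we wish.

We illustrate the use of Theorem~\ref{thm:main} with a result on global geometry. A graph is a \emph{$c$--expander} if every set $S$ containing at most half of the vertices is joined to its complement by at least $c|S|$ arcs, counted regardless of direction.

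\begin{introthm}[Expansion] \label{thm:expansion}
There exists $c_0>0$ such that the following hold for the Masur--Veech measure.
\begin{enumerate}
\item The graph $\Gamma$ is a $c_0$--expander with probability tending to $1$ as $g\to\infty$.
\item For every $\varepsilon>0$, there exists $K$ such that for large $g$ and every $\kappa$, with probability at least $1-\varepsilon$, the surface $X$ has a subset $Y$ of area at least $1-\varepsilon$ with
\[
\diam(Y)\le K\cdot\frac{\log g}{\sqrt g}
\qquad\text{and}\qquad
\int_Y|f-f_Y|\le\frac{K}{\sqrt g}\int_Y|\nabla f|
\]
for every Lipschitz function $f$ on $X$. Here $f_Y$ is the mean of $f$ on $Y$.
\end{enumerate}
\end{introthm}

The second inequality implies that dividing $X$ into two parts of equal area requires curves of total length at least of order $\sqrt g$. Applied to each variable of the distance function in turn, it also shows that the distance between two random points of $X$ fluctuates only by $O(1/\sqrt g)$. We do not estimate the diameter of all of $X$ here.

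\begin{rem}[Connected components]
When a stratum has even and odd spin components, each carries asymptotically half of the volume \cite{CMSZ}. Hence Theorem~\ref{thm:main} remains true if both measures are conditioned on one of them. Hyperelliptic components have vanishing relative volume, and our asymptotic results give no information about them.
\end{rem}

The proof of Theorem~\ref{thm:main} goes as follows. The lengths of the zippers in Veech's construction form a positive circulation on $\Gamma$. Passing from the circulation to its transition probabilities gives Theorem~\ref{thm:exact}. This change of variables was used by Sabot for random walks in Dirichlet environments \cite{Sabot}. Next, we show that a uniform element of $\cR(\kappa)$ can be revealed one arc at a time, with each new arc almost uniform. This rests on a formula of Boccara \cite{Boccara}, which Delecroix used to count Rauzy classes \cite{Delecroix}. We then find the limit law of $T$ by exploring $\Gamma$ along random walks, in the manner of Bordenave, Caputo, and Salez \cite{BCS}. Similar Poisson products describe characteristic polynomials of sums of independent random permutation matrices \cite{CLZ}.

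The main difficulty is that rare chains with very small $T$ could carry much of the Masur--Veech measure. We do not estimate these chains directly. The limit law of $1/T$ turns out to have mean $\frac12$, while Aggarwal's volume asymptotics \cite{Aggarwal} show that the mean of $\phi(\mu_w)/T$ also tends to $\frac12$. So the rare chains carry no mass. The form of the conclusion is familiar from the small subgraph conditioning method of Robinson--Wormald and Janson \cite{RW,Janson}. Here the volume asymptotics take the place of the second moment computation in that method.

\section{Zippered rectangles as Markov chains}

We recall Veech's construction \cite{Veech}; see also \cite[Sections 2 and 3]{Boissy}. A permutation is \emph{irreducible} if there is no $0<k<n$ for which the first $k$ letters of the two rows form the same set. For $\tau\in\mathbb R^{\cA}$, let $t_v$ be the sum of the $\tau_u$ along the top row up to and including $v$. Let $b_v$ be the negative of the corresponding sum along the bottom row. In particular,
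\[
\sigma:=\sum_v\tau_v=t_e=-b_w .
\]
A \emph{suspension datum} is a triple $(\pi,\lambda,\tau)$ with $\pi$ irreducible, all $\lambda_v>0$, $t_v>0$ for $v\ne e$, and $b_v>0$ for $v\ne w$. It defines a translation surface made of rectangles $R_v$ of width $\lambda_v$ and height $h_v=t_v+b_v$, standing on a horizontal interval. If $v'$ and $v''$ are the predecessors of $v$ in the top and bottom rows, then also
\begin{equation} \label{eq:conservation}
h_v=t_{v'}+b_{v''},
\end{equation}
where a missing predecessor contributes $0$.

We use the following standard facts. For $\pi\in\cR(\kappa)$, the numbers $\lambda_v+i\tau_v$ are the periods of an integral basis of relative homology, so $\nu=d\lambda\,d\tau$ on the space $\cH(\kappa,0)$ of pointed surfaces. For almost every pointed surface, the suspension data that represent it form a single bi-infinite orbit of Rauzy--Veech induction. Along this orbit, the total height $H=\sum h_v$ increases, with limits $0$ and $\infty$.

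If $\lambda_w>\lambda_e$, a step of the induction adds $h_w$ to $h_e$, leaves the other heights and the bottom row unchanged, and produces a datum with $\sigma>0$. If $\lambda_w<\lambda_e$, the rows exchange their roles and the new datum has $\sigma<0$. Hence the predecessor of a datum with $\sigma>0$ has total height $H-h_w$.

\begin{definition}[Standard datum]
The \emph{standard datum} of a pointed surface $(X,x)$ is the first datum in its orbit for which $H\ge\sqrt{n\cdot\area(X)}$.
\end{definition}

Reflection by $z \mapsto \bar z$ preserves $\nu$, exchanges the rows, and changes the sign of $\sigma$. So we may restrict to $\sigma>0$ and account for the other half of the space by the sign in Definition~\ref{def:model}.

The graph $\Gamma$ is strongly connected. Indeed, every vertex leads to $e$ along the top row. The set of vertices reachable from $e$ is a final segment of both rows, so it is all of $\cA$. A \emph{circulation} is a function on the arcs for which inflow equals outflow at every vertex.

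\begin{lem}[Zippers form a circulation] \label{lem:circulation}
For $v \ne w$, assign $b_v$ to the bottom arc leaving $v$ and $t_v$ to the other arc leaving $v$. Assign $h_w$ to the arc leaving $w$. This defines a linear isomorphism from $\mathbb R^\cA$ to the space of circulations which identifies the integer lattices. Suspension data with $\sigma>0$ correspond to positive circulations, and the outflow at $v$ is $h_v$.
\end{lem}

\begin{proof}
The outflow at $v$ is $h_v$ by definition. The arc leaving $w$ and the further arc leaving $e$ have the same head, and together they carry $h_w+\sigma=t_w$. So the inflow at $v$ is $h_v$ by \eqref{eq:conservation}. The circulation determines all $t_v$, and hence $\tau$, by integral formulas. Since $\Gamma$ is connected and has $2n-1$ arcs, the space of circulations has dimension $n$. This proves the first claim. For a suspension datum, $h_w>0$ by \eqref{eq:conservation}. Conversely, a positive circulation has $t_w=h_w+\sigma>0$. All other inequalities are the same on the two sides.
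\end{proof}

In Veech's construction, the value of this circulation on an arc $u\to v$ is the length of the corresponding segment shared by the right side of $R_u$ and the left side of $R_v$. Dividing it by $h_u$ defines transition probabilities. Conservation of flow says that $h=H\mu$. Thus positive circulations are parametrized by the pairs $(p,H)$.

\begin{proof}[Proof of Theorem~\ref{thm:exact}]
We first compute $d\tau$ in these coordinates. A positive function on the arcs is described by its outflows $h_v$ and its splitting ratios $p_v$, and the Lebesgue measure on such functions is $\big(\prod_{v\ne w}h_v\big)\,dh\,dp$. The circulations are cut out by the equations $D_v=0$ for $v\ne w$, where $D=h(I-P)$ is outflow minus inflow. As $\Gamma$ is connected, the map $(D_v)_{v\ne w}$ is surjective on integer points. So the Lebesgue measure is also $d\tau\,\prod_{v\ne w}dD_v$.

For fixed $p$ and $h_w$, the map $(h_v)_{v\ne w}\mapsto(D_v)_{v\ne w}$ has Jacobian equal to the minor of $I-P$ obtained by deleting row and column $w$. The adjugate of $I-P$ has trace $T$, and all of its rows are equal and proportional to $\mu$. Hence this minor is $\mu_wT$, and
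\[
d\tau=\frac{\prod_{v\ne w}h_v}{\mu_wT}\,dh_w\,dp .
\]
With $a_v=\lambda_vh_v$, we obtain
\begin{equation} \label{eq:jacobian}
d\lambda\,d\tau=\frac{1}{\mu_wT}\ da\,dp\,\frac{dH}{H}.
\end{equation}

Let $A=\sum a_v$ be the area. The datum is standard exactly when $(1-\mu_w)H<\sqrt{nA}\le H$, that is, when $H=\sqrt{nA}\,(1-\mu_w)^{-s}$ for some $s\in[0,1)$. So the data of Definition~\ref{def:model} parametrize unit area pointed surfaces bijectively, up to null sets. By \eqref{eq:jacobian},
\begin{equation} \label{eq:measure}
e^{-A}\,d\nu=e^{-A}da\cdot\frac{\phi(\mu_w)}{T}\,dp\,ds .
\end{equation}
Rescale all surfaces to unit area. The left side of \eqref{eq:measure} becomes a multiple of $\PP_\kappa$, and $e^{-A}da$ becomes the uniform probability measure on the simplex. This gives the density.

Finally, we compare total masses. The complex dimension of $\cH(\kappa)$ is $n-1$, and the marked point contributes a factor $A$. So the left side of \eqref{eq:measure} has mass
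\[
\frac1{m_\kappa}\int_{\cH(\kappa)}A\,e^{-A}\,d\nu=\frac{(n-1)!\,\Vol(\kappa)}{2\,m_\kappa}.
\]
Counting both signs, the right side has mass $2\sum_\pi\int\phi(\mu_w)\,T^{-1}dp$.
\end{proof}

\begin{rem}[Tori]
The formula also applies to $\kappa=(0)$, where $n=3$. The three irreducible permutations contribute $\Li_2(\frac12)$, $-\Li_2(-\frac12)$, and $-\Li_2(-2)-\frac{\pi^2}{12}$. These add up to $\frac{\pi^2}6$, which gives the familiar volume $\frac{\pi^2}3$.
\end{rem}

\section{The uniform Rauzy permutation}

Let $\Omega=\cA\cup\{*\}$. Close up the top and bottom rows through the symbol $*$ to get two cycles $\alpha$ and $\beta$ of length $n+1$, and set $c=\beta^{-1}\alpha$. Then $\alpha(e)=\beta(w)=*$ and $w=c(e)$.

In the polygon of a suspension, the top vertex following the side $v$ is identified with the top vertex following the side $c(v)$. Here $*$ stands for the leftmost vertex and $e$ for the rightmost one. So the singularities correspond to the cycles of $c$. The cone angle is $2\pi$ times the number of elements of the cycle other than $*$ and $e$ (see \cite{Veech,Delecroix}).

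Fix the name of the letter $e$. For $\pi\in\cR(\kappa)$, the permutation $c$ is therefore obtained as follows. Start with a permutation of $\cA\setminus\{e\}$ with cycle lengths $1,k_1+1,\dots,k_\ell+1$. Insert $*$ into the cycle of length $1$. Then insert $e$ in any of the $n-1$ places for which $c(e)\ne*$. The number of such $c$ is
\begin{equation} \label{eq:number_c}
(n-1)\cdot\frac{(n-1)!}{z_\kappa},\qquad\text{where } z_\kappa=m_\kappa\prod_{i}(k_i+1).
\end{equation}
Each of them is even and has no fixed point, and the cycle containing $e$ has length at least $3$.

Let $\cS(\kappa)$ be the set of all permutations $\pi$, irreducible or not, for which $c$ has this form. Then $\cR(\kappa)$ is the set of irreducible elements of $\cS(\kappa)$. For a uniform element of $\cS(\kappa)$ and given $c$, the permutation $\beta$ is uniform subject to the conditions that $\beta$ and $\beta c$ are full cycles and $\beta(w)=*$. We work with this law until the end of Section~\ref{sec:det}, and all estimates are uniform in $c$.

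Call a partial injection $\beta_0$ of $\Omega$ \emph{admissible} if $\beta_0(w)=*$ and neither of the partial maps $\beta_0$ and $\beta_0c$ has a cycle. The following lemma is proved in the appendix.

\begin{lem}[Number of extensions] \label{lem:extension}
Let $\beta_0$ be admissible and defined at $j\le n/10$ points. The number of extensions $\beta$ of $\beta_0$ for which $\beta$ and $\beta c$ are full cycles is $2\,(n-1-j)!\,\big(1+O(j/n)\big)$.
\end{lem}

So we can reveal $\beta$ gradually, forward or backward. If $j=o(n)$ values are known, then any further value that preserves admissibility has conditional probability
\begin{equation} \label{eq:reveal}
\frac{1+O(j/n)}{n}.
\end{equation}
For a given argument, all unused values except at most two preserve admissibility.

\begin{lem}[Number of permutations] \label{lem:count}
As $g\to\infty$, we have $|\cR(\kappa)|\sim|\cS(\kappa)|\sim2\,(n-1)!/z_\kappa$.
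\end{lem}

\begin{proof}
Multiply \eqref{eq:number_c} by the count in Lemma~\ref{lem:extension} for $j=1$, and divide by the $(n-1)!$ namings of the letters other than $e$. This gives the estimate for $\cS(\kappa)$.

It remains to show that a uniform element of $\cS(\kappa)$ is irreducible with probability tending to $1$. Let $j=\lceil n^{2/3}\rceil$. If $\pi$ is reducible, then one of the following occurs:
\begin{enumerate}
\item the first bottom letter is among the first $j$ top letters,
\item the letter $w$ is among the last $j$ top letters,
\item the first $j$ top letters avoid the set $S$ of the last $j$ bottom letters.
\end{enumerate}
The first bottom letter is $\alpha(c^{-1}(*))$. So the first two events each require a given letter to lie near one end of the top row. Revealing this row from that end, we see from \eqref{eq:reveal} that they have probability $O(j/n)$.

For the third event, reveal $S$ first. The expected size of $S\cap c^{-1}(S)$ is $O(j^2/n)=o(j)$, so we may assume that $|c^{-1}(S)\setminus S|\ge j/2$. Now reveal the top row from its beginning. Until it meets $c^{-1}(S)$, each step reveals a new value of $\beta$, and this value lies in $c^{-1}(S)$ with probability at least $j/(4n)$. The letter after an element of $c^{-1}(S)$ belongs to $S$. So the remaining probability is at most $(1-j/(4n))^{j-1}=o(1)$.
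\end{proof}

In particular, convergence in law and in probability for $\cS(\kappa)$ implies the same under $\QQ_\kappa$.

\section{The determinant} \label{sec:det}

If all $\xi_i$ have modulus less than $1$, then
\begin{equation} \label{eq:logT}
-\log T=\sum_{k\ge1}\frac{\tr P^k-1}{k}.
\end{equation}
Set $t=\lceil(\log n)^2\rceil$. We treat separately the terms with $k$ bounded, those with $k$ large but at most $2t$, and those with $k>2t$. We write $\epsilon_n$ for any quantity of size $O((\log n)^C/n)$ with $C$ a constant.

To each vertex we assign \emph{ports}, which are elements of $\Omega \setminus \{w\}$. The ports of $v\ne e,w$ are $v$ and $c(v)$. The ports of $e$ are $e$ and $c(w)$, and the only port of $w$ is $c(w)$. The arcs leaving a vertex then correspond to its ports $y$, and they end at the vertices $\beta(y)$. We measure distance in $\Omega$ along the cycles of $c$. Two vertices that share a port are at distance at most $2$.

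We will run a bounded number of walks one after another, each with at most $2t$ steps. Given $\beta$ and $p$, they move independently according to $P$. We reveal $\beta(y)$ when the port $y$ is used for the first time. A \emph{draw} is either such a revelation or the choice of a uniform starting vertex. A draw is a \emph{coincidence} if its result is within distance $4$ of $w$ or of a vertex visited earlier. We use four observations.
\begin{itemize}
\item By \eqref{eq:reveal}, the probability of at least $m$ coincidences is $\epsilon_n^m$ for each fixed $m$.
\item After a draw that is not a coincidence, the walk is at a new vertex whose two ports belong to no earlier vertex. So its next step is again a draw, and it visits only new vertices until the next coincidence.
\item The result of the first coincidence shares ports with at most one earlier vertex.
\item Averaged over $p$, the probability of taking a given port in each of $r$ departures from a vertex $v\ne w$ is $1/(r+1)$. In particular, the second departure repeats the first with probability $2/3$.
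\end{itemize}

\begin{lem}[Short cycles] \label{lem:poisson}
Fix $K$. With probability tending to $1$, the simple directed cycles of length at most $K$ are pairwise disjoint. Their numbers converge in law to independent Poisson variables with means $\rho_1=0,\rho_2,\dots,\rho_K$. In the limit, their weights are independent, and the weight of a cycle of length $j$ is a product of $j$ independent uniform numbers.
\end{lem}

\begin{proof}
We compute the expected number of $m$--tuples of distinct rooted cycles with given lengths. It is $n^m$ times a sum, over the sequences of port choices, of the probability that these choices trace such a tuple from $m$ uniform starting points. Each cycle needs a coincidence, either at its start or when an arc ending at its start is revealed. Tuples with more than $m$ coincidences contribute $n^m\epsilon_n^{m+1}=o(1)$. So we may assume that each cycle has exactly one.

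Suppose inductively that the vertices of the earlier cycles are pairwise at distance more than $4$. If the only coincidence of the next cycle is its start, then it uses only known ports and retraces an earlier cycle. This is excluded. Hence its only coincidence is its closing step, and its vertices are far from each other, from $w$, and from all earlier ones. For length $j$, the closing step is admissible unless all arcs are top arcs or all are bottom arcs. So $2^j-2$ sequences are allowed, and each closes with probability $(1+o(1))/n$.

Dividing by the $j$ possible roots, we obtain the factorial moments of independent Poisson variables with means $\rho_j$. The case $m=2$ gives disjointness. The claim on weights follows since $p$ is independent of $\Gamma$.
\end{proof}

\begin{lem}[Closed walks of intermediate length] \label{lem:middle}
We have
\[
\lim_{K\to\infty}\ \limsup_{g\to\infty}\ \EE\sum_{K<k\le2t}\frac{|\tr P^k-1|}{k}=0 .
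\]
\end{lem}

\begin{proof}
The mean of $\tr P^k$ is $n$ times the probability that a walk from a uniform vertex is back at its start at time $k$. This requires a coincidence that reveals an arc ending at the start. Walks with another coincidence contribute $\epsilon_n$. In the remaining case, the walk closes a simple cycle of some length $j$ and cannot return if it leaves that cycle. So it goes around $r=k/j$ times, and
\[
\EE\tr P^k=\sum_{jr=k}\frac{2^j-2}{(r+1)^j}+\epsilon_n=:1+x_k+\epsilon_n .
\]

For the second moment, we run two walks from independent uniform vertices. Up to an error $\epsilon_n$, each has exactly one coincidence. If the second walk closes a cycle of its own, the contribution is $(1+x_k)^2+\epsilon_n$. Otherwise, it starts at one of the $j$ vertices of the first cycle and goes around it $r$ times. Hence
\[
\Var\big(\tr P^k\big)=\sum_{jr=k}\frac{j\,(2^j-2)}{(2r+1)^j}+\epsilon_n=:y_k+\epsilon_n .
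\]
The terms with $j=1$ vanish in both formulas. Therefore
\[
\sum_k|x_k|\le2+\sum_{j,r\ge2}\Big(\frac2{r+1}\Big)^j<\infty,
\qquad
\sum_ky_k\le\sum_{j\ge2,\ r\ge1}j\Big(\frac2{2r+1}\Big)^j<\infty .
\]
By the Cauchy--Schwarz inequality, $\sum_k(|x_k|+\sqrt{y_k})/k$ converges. The errors add up to at most $2t\sqrt{\epsilon_n}=o(1)$.
\end{proof}

Let $U$ be the $n\times n$ matrix with all entries $1/n$, and let $u$ be one of its rows. We write $\|\cdot\|$ for the Euclidean norm of a vector and the Hilbert--Schmidt norm of a matrix.

\begin{lem}[Mixing] \label{lem:mixing}
As $g\to\infty$, we have $n\,\EE\|uP^t\|^2\to\frac32$ and $\EE\|(I-U)P^t\|^2\to0$.
\end{lem}

\begin{proof}
Run two walks for $t$ steps. Let $q_{\mathrm{ind}}$ be the probability that they end at the same vertex when they start at independent uniform vertices. Let $q_{\mathrm{same}}$ be this probability when they start at the same uniform vertex. Then
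\[
\EE\|uP^t\|^2=q_{\mathrm{ind}},\qquad \EE\|(I-U)P^t\|^2=n\,(q_{\mathrm{same}}-q_{\mathrm{ind}}).
\]
We show that $nq_{\mathrm{ind}}$ and $nq_{\mathrm{same}}$ both tend to $\frac32$. Two or more coincidences have probability $o(1/n)$, so we assume that there is at most one. Let $v_0,\dots,v_t$ be the vertices of the first walk.

\emph{Independent starts.} The coincidence must occur in the second walk, say at time $i$ and with result $z$. From then on, this walk can use only known ports. If $z$ shares a port with an earlier vertex of the second walk, known ports do not lead to $v_t$. So $z$ must have the port that the first walk used at the same time $i$. For $i\ge1$, we cannot have $z=v_i$, since $\beta$ is injective. This excludes $i=t$, and for $0<i<t$ it leaves exactly one choice: the other vertex with that port.

This choice is admissible, because all revealed arcs go forward in time. The second walk takes the required port at $z$ with probability $\frac12$, and then follows the first walk with probability $\frac23$ at each step. The case $i=0$ contributes $O((2/3)^t)$ to $nq_{\mathrm{ind}}$. Hence
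\[
nq_{\mathrm{ind}}=\sum_{i=1}^{t-1}\frac12\Big(\frac23\Big)^{t-i-1}+o(1)\longrightarrow\frac32 .
\]

\emph{Same start, different paths.} Suppose first that the second walk has no coincidence, so that it uses only ports used by the first walk. If the first walk has a coincidence, identify its result with the earlier vertex that shares a port with it, if there is one. The first walk then consists of a simple path, possibly followed by travel along one simple cycle and by a simple path leaving that cycle. In such a graph, a route between two given vertices is determined by its length. So the two paths cannot be different.

Thus the coincidence lies in the second walk. The second walk first chooses a different port at time $m$ with probability $\frac13(\frac23)^m$, and the coincidence happens at a time $i>m$. Rejoining the first walk at or before $v_m$ makes it too late to reach $v_t$. The rest of the analysis is as above. The contribution to $nq_{\mathrm{same}}$ is
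\[
\sum_{0\le m<i<t}\frac13\Big(\frac23\Big)^m\cdot\frac12\Big(\frac23\Big)^{t-i-1}+o(1)\longrightarrow\frac32 .
\]

\emph{Same start, same path.} If $v_0,\dots,v_{t-1}$ are distinct, the second walk copies the first with probability at most $(2/3)^{t-1}=o(1/n)$. Otherwise, the path departs from $a$ distinct vertices, then from the vertices of a cycle of some length $j$, and finally from $b$ further distinct vertices. None of them is $w$. The path goes around the cycle at least $r=\lfloor(t-a-b-1)/j\rfloor\ge1$ times. Given $a$, $j$, and the port choices, the draw that closes the cycle has probability $O(1/n)$. Summing over the port choices, the contribution to $nq_{\mathrm{same}}$ is at most a constant times
\[
\sum_{a,b,j\,:\ r\ge1}\Big(\frac23\Big)^{a+b}\Big(\frac2{2r+1}\Big)^j .
\]
Each term is at most $(2/3)^{a+b+j}$ and tends to $0$ as $t\to\infty$. So the sum tends to $0$.
\end{proof}

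We record a consequence for the stationary vector. We have $\mu-uP^t=\mu(I-U)P^t$, so $\|\mu\|\le2\|uP^t\|$ with probability tending to $1$. By Markov's inequality, for every $B>0$,
\begin{equation} \label{eq:stationary}
\limsup_{g\to\infty}\ \QQ_\kappa\big(n\|\mu\|^2>B\big)\le\frac6B .
\end{equation}
In particular, $\mu_w\to0$ and $\phi(\mu_w)\to1$ in probability.

\begin{thm}[The determinant is given by the short cycles] \label{thm:det}
For every $\delta>0$, we have
\[
\lim_{K\to\infty}\ \limsup_{g\to\infty}\ \QQ_\kappa\Big(\Big|\log\frac2T-\log W_K\Big|>\delta\Big)=0 .
\]
\end{thm}

\begin{proof}
The eigenvalues of $(I-U)P^t$ are $0,\xi_2^t,\dots,\xi_n^t$. Hence $\sum|\xi_i|^{2t}\le\eta:=\|(I-U)P^t\|^2$, and $\eta\to0$ in probability by Lemma~\ref{lem:mixing}. When $\eta<1$, the expansion \eqref{eq:logT} is valid and
\[
\sum_{k>2t}\frac{|\tr P^k-1|}{k}\le\frac1{2t}\sum_{k>2t}\eta^{k/2t}\le\frac{\eta}{\log(1/\eta)} .
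\]
By Lemma~\ref{lem:middle}, it remains to consider the terms with $k\le K$. When the cycles of length at most $K$ are disjoint, these terms add up to
\[
\sum_{|\gamma|\le K}\ \sum_{r\le K/|\gamma|}\frac{p_\gamma^r}{r}\ -\ \sum_{j\le K}\frac1j .
\]
Replace the inner sum by $-\log(1-p_\gamma)$. By Lemma~\ref{lem:poisson}, the error converges in law to a nonnegative variable with mean
\[
\sum_{j=2}^K\rho_j\sum_{r>K/j}\frac1{r\,(r+1)^j}.
\]
This is part of the convergent double series over $j,r\ge2$, and it tends to $0$ as $K\to\infty$. So $-\log T$ is approximated in probability by $\log W_K+\sum_{j\le K}(\theta_j-1/j)$, where we set $\theta_1=0$.

Finally, write $\theta_j=\sum_{m\ge2}(2^j-2)/(j\,m^j)$ and combine the term $m=2$ with $-1/j$. Summing over $j$ gives
\[
\sum_{j\ge1}\Big(\theta_j-\frac1j\Big)=-2\log2+\sum_{m\ge3}\log\frac{(m-1)^2}{m(m-2)}=-\log2 . \qedhere
\]
\end{proof}

\section{Proof of the main theorem}

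We prove Theorems~\ref{thm:main} and \ref{thm:limit} together. Let $W_K^\infty$ be the product \eqref{eq:WK} formed with the limiting Poisson process of weights from Lemma~\ref{lem:poisson}.

\begin{lem}[The limiting product] \label{lem:W}
As $K\to\infty$, the variables $W_K^\infty$ converge almost surely and in $L^1$ to a variable $W$ with $\EE W=1$ and $W>0$ almost surely.
\end{lem}

\begin{proof}
If $p$ is a product of $j$ independent uniform numbers, then $\EE p^r=(r+1)^{-j}$, so $\EE(1-p)^{-1}=\zeta(j)$. Hence the factors in \eqref{eq:WK} indexed by $j=2,3,\dots$ are independent and have mean $1$. For $j\ge3$, the second moment of the $j$--th factor is
\[
\exp\Big(\rho_j\,\EE\frac{p^2}{(1-p)^2}\Big)=\exp\Big(\rho_j\sum_{r\ge2}\frac{r-1}{(r+1)^j}\Big)=\exp\Big(O\big((2/3)^j\big)\Big).
\]
So the partial products over $j\ge3$ form a martingale that is bounded in $L^2$. Multiplying by the independent factor for $j=2$ gives the stated convergence. The $j$--th factor differs from $1$ by $O((2/3)^{j/2})$ in $L^1$. Hence the product of these positive factors converges absolutely almost surely, and $W>0$.
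\end{proof}

Aggarwal proved in \cite[Theorem 1.4]{Aggarwal} that, uniformly in $\kappa$,
\[
\Vol(\kappa)=\frac{4}{\prod_i(k_i+1)}\cdot\big(1+O(1/g)\big).
\]
Together with Theorem~\ref{thm:exact} and Lemma~\ref{lem:count}, this gives
\[
\EE_{\QQ_\kappa}\frac{\phi(\mu_w)}{T}=\frac{(n-1)!\,\Vol(\kappa)}{4\,m_\kappa\,|\cR(\kappa)|}\longrightarrow\frac12 .
\]
Hence $F_\kappa=(2+o(1))\,\phi(\mu_w)/T$. By Theorem~\ref{thm:det}, \eqref{eq:stationary}, and Lemmas~\ref{lem:poisson} and \ref{lem:W}, the law of $F_\kappa$ under $\QQ_\kappa$ converges to the law of $W$.

Both $F_\kappa$ and $W$ have mean $1$. So for every $L>0$,
\[
\EE_{\QQ_\kappa}(F_\kappa-L)^+=1-\EE_{\QQ_\kappa}\min(F_\kappa,L)\longrightarrow\EE(W-L)^+ .
\]
There are only finitely many strata in each genus. It follows that $\EE_{\QQ_\kappa}(F_\kappa-L)^+\to0$ as $L\to\infty$, uniformly over all strata. Since $W$ and every $F_\kappa$ are positive, we also have $\QQ_\kappa(F_\kappa<1/L)\to0$ uniformly. Theorem~\ref{thm:main} now follows from the inequalities
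\[
\PP_\kappa(E)\le L\,\QQ_\kappa(E)+\EE_{\QQ_\kappa}(F_\kappa-L)^+,
\qquad
\QQ_\kappa(E)\le L\,\PP_\kappa(E)+\QQ_\kappa(F_\kappa<1/L).
\]

For Theorem~\ref{thm:limit}, put $G=\min(W_K,K)$, and let first $g$ and then $K$ tend to infinity. The difference $F_\kappa-G$ tends to $0$ in probability by Theorem~\ref{thm:det}. As the densities are uniformly integrable, $\EE_{\QQ_\kappa}(F_\kappa-G)^+$ tends to $0$. For fixed $K$, the limit of $\EE_{\QQ_\kappa}G$ is $\EE\min(W_K^\infty,K)\le1$. The first claim follows, since
\[
\EE_{\QQ_\kappa}|F_\kappa-G|=2\,\EE_{\QQ_\kappa}(F_\kappa-G)^++\EE_{\QQ_\kappa}G-1 .
\]
Consequently, the limit law of the cycles of length at most $K$ under $\PP_\kappa$ is the Poisson law of Lemma~\ref{lem:poisson} reweighted by $W_K^\infty$. This is the Poisson process whose intensity has been multiplied by $1/(1-p)$. Its mean number of cycles of length $j$ is $\zeta(j)\rho_j$. \qed

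\section{Expansion}

We now prove Theorem~\ref{thm:expansion}. By Theorem~\ref{thm:main}, it suffices to prove both parts for $\QQ_\kappa$.

\begin{proof}[Proof of part 1]
Since $\Gamma$ is connected, we only need to consider sets $S$ of size $m$ with $1/c_0<m\le n/2$. By Lemma~\ref{lem:count}, we may treat these with $\pi$ uniform in $\cS(\kappa)$ and $c$ fixed. Set $M=n+1$ and $q=4c_0m$. If $S$ has fewer than $c_0m$ boundary arcs, then $|\alpha(S)\setminus S|$ and $|\beta(S)\setminus S|$ are at most $q/2$. Therefore $|c(S)\setminus S|\le q$.

Let $I=m\log\frac Mm+(M-m)\log\frac M{M-m}$. Let $N$ be the number of subsets of $\Omega$ of size at most $q$, so that $N\le(3M/q)^q$. A set with $|c(S)\setminus S|\le q$ consists of at most $m/2$ whole cycles of $c$ and at most $q$ intervals in other cycles. As $c$ has at most $M/2$ cycles, the entropy bound for binomial sums shows that there are at most $\exp(I/2)\,N^2$ such sets.

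By Lemma~\ref{lem:extension} with $j=1$, the law of $\beta$ has density at most $M^3$ with respect to a uniform permutation of $\Omega$. So for a given $S$, the probability that $|\beta(S)\setminus S|\le q$ is at most
\[
M^3N^2\binom Mm^{-1}\le2M^4N^2\exp(-I).
\]
Since $M/m\ge2$, we can choose $c_0<1/20$ so small that $N^4\le(M/m)^{m/4}$ for all these $m$. The expected number of sets that violate expansion is then at most
\[
2M^4\sum_{20<m\le M/2}\Big(\frac mM\Big)^{m/4}=o(1). \qedhere
\]
\end{proof}

\begin{proof}[Proof of part 2]
Put $y_v=n\mu_v$. By \eqref{eq:stationary}, there is $B=B(\varepsilon)$ such that $\sum y_v^2\le Bn$ with probability at least $1-\varepsilon/2$ for large $g$. We work on this event, where $h_v=(1+o(1))\,y_v/\sqrt n$. We may also assume that $\Gamma$ is a $c_0$--expander. By the law of large numbers, we may further assume that $\sum a_v^2\le3/n$ and that the sum of $\log(1/p)$ over the probabilities $p$ of all arcs is at most $3n$.

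We first show that few rectangles are very low. By the Cauchy--Schwarz inequality, at least $n/(4B)$ vertices have $y_v\ge\frac12$. Fix $\eta<1/(4B)$, and suppose that at least $\eta n$ vertices have $y_v<\delta$. For each $r\in[\delta,\frac12]$, the set $\{v: y_v<r\}$ has at least $c_0\eta n$ boundary arcs. In-degree and out-degree agree at all but boundedly many vertices, so at least $c_0\eta n/3$ of these arcs enter the set. An arc $v\to v'$ of probability $p$ satisfies $y_{v'}\ge p\,y_v$. Hence it enters the set only for $\log r$ in an interval of length at most $\log(1/p)$. Integrating over $\log r$ gives
\[
\frac{c_0\eta n}{3}\,\log\frac1{2\delta}\le3n ,
\]
which is false for small $\delta=\delta(\eta)$.

Call $v$ \emph{good} if $y_v$ and $na_v$ lie in $[\delta,1/\delta]$ and the arcs leaving $v$ have probability at least $\delta$. We combine the previous paragraph, the identity $\sum y_v=n$, and the law of large numbers. For small $\delta$ and outside an event of probability $o(1)$, the set $Z$ of vertices that are not good has size at most $4\eta n$.

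Let $Z'$ be a largest set of at most $n/2$ good vertices that is joined to the other good vertices by at most $c_0|Z'|/2$ arcs. All degrees in $\Gamma$ are at most $5$, so expansion gives $|Z'|\le10|Z|/c_0$. For small $\eta$, the set $V=\cA\setminus(Z\cup Z')$ spans a $(c_0/2)$--expander. Indeed, let $S\subseteq V$ with $|S|\le|V|/2$. If $|S\cup Z'|\le n/2$, the claim follows from the maximality of $Z'$. Otherwise $|S|\ge n/4$, and $S$ is joined to $V\setminus S$ by at least $c_0|S|-5|Z\cup Z'|\ge c_0|S|/2$ arcs.

Let $Y$ be the union of the rectangles $R_v$ with $v\in V$. Its complement has area at most $(3|Z\cup Z'|/n)^{1/2}$, which is less than $\varepsilon$ for small $\eta$. The sides of these rectangles, and the segments along which arcs within $V$ glue them, have lengths comparable to $1/\sqrt n$. Here and below, constants depend only on $\varepsilon$. An expander of bounded degree has diameter $O(\log n)$, and $2g<n<4g$. This gives the bound on $\diam(Y)$.

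Let $f_v$ be the mean of $f$ on $R_v$. The Poincar\'e and trace inequalities for a rectangle give, for $v\in V$ and for arcs $v\to v'$ within $V$,
\[
\int_{R_v}|f-f_v|\le\frac C{\sqrt n}\int_{R_v}|\nabla f|,
\qquad
|f_v-f_{v'}|\le C\sqrt n\int_{R_v\cup R_{v'}}|\nabla f| .
\]
If $\bar f$ is a median of the numbers $f_v$, then expansion applied to their level sets gives
\[
\sum_{v\in V}|f_v-\bar f|\le\frac2{c_0}\sum_{v\to v'}|f_v-f_{v'}| .
\]
Each rectangle in $Y$ has area $O(1/n)$, so $\int_Y|f-\bar f|\le C'n^{-1/2}\int_Y|\nabla f|$. Replacing $\bar f$ by $f_Y$ costs at most a factor $2$.
\end{proof}

\section{Appendix}

Here we prove Lemma~\ref{lem:extension}. Let $c'$ be a permutation of $M$ points with cycle lengths $l_1,l_2,\dots$, and let $B(c')$ be the number of ways to write it as a product of two $M$--cycles. Boccara's formula \cite{Boccara} states that
\[
B(c')=(M-1)!\int_0^1\prod_i\big((1-x)^{l_i}-(-x)^{l_i}\big)\,dx .
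\]

\begin{lem}[Products of two full cycles] \label{lem:boccara}
If $c'$ is even and has $f\le M/2$ fixed points, then
\[
B(c')=2\,(M-2)!\,\Big(1+O\Big(\frac{f+1}M\Big)\Big).
\]
\end{lem}

\begin{proof}
Since $c'$ is even, the integrand is invariant under $x\mapsto1-x$, and we may restrict to $x\le\frac12$. Fixed points contribute the factor $1$. Put $L=M-f$. A factor with $l_i\ge2$ has absolute value at most $((1-x)^2+x^2)^{l_i/2}\le(1-x)^{l_i/2}$. So the range $x>L^{-1/2}$ contributes $O(\exp(-\sqrt L/2))$. For $x\le L^{-1/2}$, the integrand is $(1-x)^L(1+O(Lx^2))$. Hence the integral over $[0,\frac12]$ is $1/L+O(1/L^2)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:extension}]
Let $D$ be the domain of $\beta_0$, let $R$ be its range, and put $\Omega'=\Omega\setminus R$. For $v\in\Omega'$, let $\psi(v)$ be the last point of the forward orbit of $v$ under the partial map $\beta_0$. Let $\chi(v)$ be the last point of its forward orbit under $\beta_0c$. Both $\psi$ and $c\chi$ are bijections from $\Omega'$ to $\Omega\setminus D$.

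Let $\beta$ be any permutation extending $\beta_0$, and let $\alpha=\beta c$. Their first return maps to $\Omega'$ are $\beta'=\beta\psi$ and $\alpha'=\beta c\chi$. Thus $\beta\mapsto\beta'$ is a bijection from the extensions of $\beta_0$ to the permutations of $\Omega'$, and
\[
c'=(\beta')^{-1}\alpha'=\psi^{-1}c\chi
\]
does not depend on $\beta$.

By admissibility, no cycle of $\alpha$ or $\beta$ lies in $R$. So $\alpha'$ and $\beta'$ have as many cycles as $\alpha$ and $\beta$, respectively. It follows that $c'$ is even and that the number we want is $B(c')$. We have $c'(v)=c(v)$ whenever $c(v)\notin D\cup R$. As $c$ has no fixed point, $c'$ has at most $2j$. Now apply Lemma~\ref{lem:boccara} with $M=n+1-j$.
\end{proof}

\end{document}
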